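# Nash valuations of normal threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the irreducible components of the space of arcs through the singular locus of an arbitrary normal complex threefold. They are read off from the log discrepancies on its canonical modification. One half of the description holds in every dimension and extends the theorem of de Fernex and Docampo on terminal valuations. In particular, divisors of minimal discrepancy over a terminal singularity are Nash valuations, as conjectured by Lin for threefolds.

## Introduction

**0.1.** Let $X$ be a normal complex algebraic variety with singular locus $Z$. Nash [N] showed that the arcs on $X$ with origin in $Z$ form finitely many irreducible families. Each family is the closure of the set of arcs meeting some prime divisor $F$ on a resolution of $X$. We then call $F$, or $\operatorname{ord}_F$, a *Nash valuation*. Such a divisor is essential: its centre on every resolution is an irreducible component of the inverse image of $Z$. Nash asked whether the converse holds.

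It does for surfaces, by Fernández de Bobadilla and Pe Pereira [FP], and for toric varieties, by Ishii and Kollár [IK]. It fails in dimension at least 4 [IK], and also in dimension 3, by de Fernex [dF] and Johnson and Kollár [JK]. What remains of the Nash problem is to say which divisors are the Nash valuations.

**0.2.** Two general sufficient conditions are known. Lejeune-Jalabert and Reguera [LR] proved that exceptional divisors which are not uniruled are Nash valuations. De Fernex and Docampo [dFD] proved the same for the *terminal valuations*, that is, for the exceptional divisors of a minimal model over $X$.

Neither result applies when $X$ is itself terminal. Terminal threefolds have been studied through their equations: type $cA$ in [JK], type $cA/r$ by Chen [C], and type $cAx/2$ by Lin [L]. Lin conjectures that on every terminal threefold singularity the divisors of minimal discrepancy are Nash valuations.

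Here we solve the problem for *all* normal threefolds. Let $g:Y\to X$ be the canonical modification, so $Y$ has canonical singularities and $K_Y$ is $g$-ample. For a prime divisor $F$ over $X$ we denote by $a(F)\ge 1$ its log discrepancy *with respect to $Y$*. We say that $F$ *lies over $Z$* if its centre on $X$ is contained in $Z$.

**0.3. Theorem.** *Let $X$ be a normal threefold. Let $S\subset Y$ be the union of the centres of the finitely many divisors $E$ over $Z$ with $a(E)=1$. A prime divisor $F$ over $Z$ is a Nash valuation if and only if either*

(i) *$a(F)<2$, or*

(ii) *$a(F)=2$ and the centre of $F$ on $Y$ is not contained in $S$.*

The singularities need not be isolated, and $K_X$ need not be $\mathbb Q$-Cartier. The sufficiency of (i) and (ii) is a special case of the following result.

**0.4. Theorem.** *Let $X$ be a singular normal variety of any dimension, and let $\mu$ be the minimum of $a(E)$ over all divisors $E$ over $Z$. Let $F$ be a divisor over $Z$ which is not a Nash valuation. Then*
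$$a(F)\ge \mu+1 .$$
*If equality holds, then the centre of $F$ on $Y$ is contained in the centre of a divisor $E$ over $Z$ with $a(E)=\mu$.*

The terminal valuations are the divisors over $Z$ with $a(F)=1$, so we recover the theorem of [dFD] for normal varieties. When $X$ is terminal we have $Y=X$, and we obtain Lin's conjecture in every dimension.

**0.5.** *Remark.* In dimension at least 4 we only obtain this sufficient condition. Our proof of the converse uses that terminal threefold singularities are quotients of hypersurfaces.

**0.6.** In §1 we fix notation and compute the transcendence degree of a generic jet. Theorem 0.4 is proved in §2 by counting the parameters of a deformation of an arc. In §3 we bound from above the log discrepancy of a maximal family of arcs on a quotient of a complete intersection. We deduce Theorem 0.3 in §4, and we treat special cases and examples in §5.

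## 1. Basics

**1.1.** We denote by $X_\infty$ the arc scheme of a variety $X$. For a closed subset $T\subset X$, we denote by $X_\infty(T)$ the closed set of arcs with origin in $T$.

Let $F$ be a prime divisor on a smooth birational model of $X$. The generic arc through the generic point of $F$ maps to a point $\alpha_F\in X_\infty$. Suppose that the centre of $F$ lies in $T$. We call $F$ *maximal for $T$* if $\alpha_F$ is the generic point of an irreducible component of $X_\infty(T)$. Equivalently, $\alpha_F$ is not a specialization of any other point of $X_\infty(T)$.

Every irreducible component of $X_\infty(Z)$ has some $\alpha_F$ as its generic point [N], [IK]. The Nash valuations are the divisors which are maximal for $Z$.

**1.2.** A *wedge* on $X$ is a morphism $\Gamma:\operatorname{Spec}K[[s,t]]\to X$, where $K\supset\mathbb C$ is a field. Its *special arc* is obtained by putting $s=0$. Its *generic arc* is the induced arc with coefficients in $K((s))$. We use Reguera's curve selection lemma [Reg] in the following form; see also [dFD].

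**Curve selection lemma.** *If a divisor $F$ over $Z$ is not maximal for $Z$, then there is a wedge whose special arc is $\alpha_F$ and whose generic arc is a point of $X_\infty(Z)$ different from $\alpha_F$.*

**1.3.** Let $Y$ be normal with $K_Y$ $\mathbb Q$-Cartier, and let $\pi:W\to Y$ be a resolution. The log discrepancies of the prime divisors $E\subset W$ are defined by
$$K_W=\pi^*K_Y+\sum_E\,(a(E)-1)E .$$
The variety $Y$ is *canonical* if $a(E)\ge1$ for all exceptional divisors $E$ over $Y$, and *terminal* if $a(E)>1$ for all of them.

Every normal variety $X$ has a unique *canonical modification*. This is a projective birational morphism $g:Y\to X$ with $Y$ canonical and $K_Y$ $g$-ample [BCHM], [Ko, Theorem 1.31]. It is an isomorphism over $X\setminus Z$. Any minimal model over $X$ maps crepantly to $Y$, and so gives the same log discrepancies.

**1.4.** We recall the description of terminal threefold singularities by Reid and Mori [M], [Rei, §§3 and 6]. They are isolated. A singular point of index $r$ is analytically of one of the following two forms, with $b$ prime to $r$.

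1. The quotient $\mathbb A^3/\mu_r$, where $r>1$ and $\mu_r$ acts with weights $(b,-b,1)$.
2. The quotient $\{\varphi=0\}/\mu_r$, where $r\ge1$ and $\mu_r$ acts on $\mathbb A^4$ with weights $(b,-b,1,b')$. Here $\varphi$ is semi-invariant of the same weight $b'$ as the last coordinate, and defines an isolated double point.

In both cases the quotient map is the index one cover, and it is étale away from the origin. By finite determinacy we can take $\varphi$ to be a polynomial.

**1.5.** Let $W$ be smooth of dimension $n$ and let $D=\bigcup D_i$ be a simple normal crossings divisor on $W$. Consider the arcs with prescribed orders $m_i$ along the $D_i$. Let $\gamma$ be the generic point of an irreducible component of this set, and let $K$ be an algebraic closure of its residue field.

Choose étale coordinates $w_1,\dots,w_n$ at $\gamma(0)$, among which are equations for the $D_i$ through $\gamma(0)$. After renumbering, $w_i$ has order $m_i$ along $\gamma$, where $m_i=0$ for the remaining coordinates. The coefficients of the series
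$$w_i(\gamma)=\sum_{k\ge m_i}w_{ik}t^k$$
form a transcendence basis of $K$ over $\mathbb C$.

The arc $\gamma$ embeds $\mathbb C(W)$ in $K((t))$. We allow functions and forms with coefficients in a finite extension of $\mathbb C(W)$, embedded compatibly in some $K((t^{1/r}))$. For an $n$-form $\eta=f\,dw_1\wedge\dots\wedge dw_n$ we put
$$\nu(\eta):=\operatorname{ord}_t f+\sum_i m_i .$$
If $\eta$ is a rational form on $W$ with divisor $\sum k_iD_i$, then $\nu(\eta)=\sum m_i(k_i+1)$. If $\gamma$ is the generic arc through a divisor $F$ over $Y$, and a power of $\eta$ is a local generator of the corresponding pluricanonical sheaf of $Y$, then $\nu(\eta)=a(F)$.

The next lemma is a variant of the dimension count behind the change of variables formula of Denef and Loeser [DL1]; compare [dFEI]. For $I\subset\{1,\dots,N\}$ we write $dx_I=\bigwedge_{i\in I}dx_i$ and $\lambda_I=\sum_{i\in I}\lambda_i$.

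**1.6. Lemma.** *Let $x_1,\dots,x_N$ be functions, $n$ of which are algebraically independent. Let $\lambda_i\in\mathbb Q$ be such that $u_i:=t^{-\lambda_i}x_i(\gamma)$ belongs to $K[[t]]$. Put*
$$j:=\min_{|I|=n}\big(\nu(dx_I)-\lambda_I\big).$$
*For $e\ge j$, let $K_e\subset K$ be the field generated over $\mathbb C$ by the coefficients of the $u_i$ modulo $t^e$.*

(i) *The transcendence degree of $K_e$ over $\mathbb C$ is $ne-j$.*

(ii) *Suppose that $N=n$, and let $f$ be a regular function on $W$. Then the coefficients of $f(\gamma)$ modulo $t^{e-j}$ are algebraic over $K_e$.*

*Proof.* We let the $\mathbb C$-derivations $\partial$ of $K$ act coefficientwise on series. The map $\partial\mapsto(\partial w_1,\dots,\partial w_n)$ is a bijection from these derivations onto $\Lambda:=\bigoplus_i t^{m_i}K[[t]]$. By the chain rule,
$$\partial u_i=t^{-\lambda_i}\sum_k\frac{\partial x_i}{\partial w_k}\,\partial w_k .$$
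So $\partial w\mapsto\partial u$ is an injective $K[[t]]$-linear map $\Lambda\to K[[t]]^N$. The smallest order of its maximal minors is $j$. Hence its elementary divisors are $t^{j_1},\dots,t^{j_n}$ with $\sum j_i=j$, and its image modulo $t^e$ has dimension $ne-j$ over $K$. In characteristic zero this dimension is the transcendence degree of $K_e$, which proves (i).

If $\partial$ vanishes on $K_e$, then $\partial w\in t^{e-j}\Lambda$, and therefore $\partial f(\gamma)\in t^{e-j}K[[t]]$. An element of $K$ killed by all such $\partial$ is algebraic over $K_e$. This proves (ii). $\square$

## 2. An inequality for wedges

**2.1.** Let $F$ be a divisor over $Z$ which is not a Nash valuation, and let $\Gamma$ be a wedge as in (1.2). We may assume that $X$ is affine, of dimension $n$.

Choose algebraically independent $p_1,\dots,p_n\in\mathcal O(X)$ and put $\omega:=dp_1\wedge\dots\wedge dp_n$. Choose a nonzero $h\in\mathcal O(X)$ which vanishes on $Z$ and on the zeros of $\omega$ in $X\setminus Z$. The divisor $L$ of $\omega$ on $Y$ is a canonical divisor. So it is $\mathbb Q$-Cartier and $g$-ample, and its support lies in $\{h=0\}$.

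We also fix a resolution $W\to Y$ which is an isomorphism over $\{h\ne0\}$. We require that the zero set $D=\bigcup D_i$ of $h$ on $W$ has simple normal crossings, that $F$ is one of the $D_i$, and that the inverse image of $Z$ is a union of some of the $D_i$.

**2.2.** Let $d:=\operatorname{ord}_F h$. By Weierstrass preparation, $\Gamma^*h$ is a unit times a monic polynomial $q\in K[[s]][t]$ with $q\equiv t^d \bmod s$. Over a finite extension $K'$ of $K((s))$ we have
$$q=\prod_{l=0}^{k}(t-c_l)^{d_l},\qquad \sum_l d_l=d,$$
with distinct roots $c_l$ of positive $s$-adic valuation. The generic arc has its origin in $Z$, so one of the roots is zero, say $c_0=0$.

Substituting $c_l+t$ for $t$ in $\Gamma$ gives arcs
$$\beta_l:\operatorname{Spec}K'[[t]]\to X .$$
The arc $\beta_0$ is the generic arc. The others play the role of the *returns* in [FP].

Since $h$ has order $d_l$ along $\beta_l$, this arc lifts to $W$, and its orders $m_{li}$ along the $D_i$ are finite and not all zero. We put
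$$a(\beta_l):=\sum_i m_{li}\,a(D_i).$$
As $Y$ is canonical, $a(\beta_l)\ge1$. Finally we put
$$\delta:=\sum_{l=0}^k\operatorname{ord}_{\beta_l}L-\operatorname{ord}_F L .$$

**2.3. Lemma.** *We have $\delta\ge0$. If $\delta=0$, then $\Gamma$ lifts to a morphism $\operatorname{Spec}K[[s,t]]\to Y$.*

*Proof.* Take $r>0$ such that $rL$ is Cartier and $g$-very ample. Take $r'>0$ such that $B:=r'\operatorname{div}(h)-rL$ is effective. Then $\mathfrak b:=H^0(Y,\mathcal O_Y(-B))$ is an ideal of $\mathcal O(X)$ containing a power of $h$. Moreover $\mathfrak b\,\mathcal O_Y=\mathcal O_Y(-B)$, and $Y$ is the blowing-up of $\mathfrak b$. Since $\sum d_l=d$, we have
$$r\delta=\operatorname{ord}_F\mathfrak b-\sum_l\operatorname{ord}_{\beta_l}\mathfrak b .$$

In the factorial ring $K[[s,t]]$, write the ideal generated by $\Gamma^*\mathfrak b$ as $f\cdot\mathfrak c$, where $\mathfrak c$ has finite colength. The element $f$ divides a power of $q$. So up to a unit it is a distinguished polynomial in $t$, say of degree $d'$, whose roots are among the $c_l$.

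The ideal $\mathfrak c$ contains a power of $s$, and so has order zero along every $\beta_l$. Hence $\sum_l\operatorname{ord}_{\beta_l}\mathfrak b=d'$. On the other hand
$$\operatorname{ord}_F\mathfrak b=d'+\operatorname{ord}_t(\mathfrak c|_{s=0}).$$
Thus $r\delta=\operatorname{ord}_t(\mathfrak c|_{s=0})\ge0$. If this number is zero, then $\mathfrak c$ is the unit ideal, and $\Gamma$ lifts to the blowing-up of $\mathfrak b$. $\square$

The following inequality is the main point of the paper. In its proof we truncate the wedge modulo a power of $q$ instead of a power of $t$, a device taken from Drinfeld [Dr]. The use of the relative positivity of $K_Y$ to control a wedge is due to de Fernex and Docampo [dFD].

**2.4. Proposition.** *With the notation above,*
$$a(F)\ \ge\ 1+a(\beta_0)+\sum_{l=1}^k\big(a(\beta_l)-1\big)+\delta .$$

*Proof.* The order of $\omega$ along $D_i$ is $a(D_i)-1+\operatorname{ord}_{D_i}L$. So the number $\nu(\omega)$ of (1.5) equals
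$$\nu_F:=a(F)+\operatorname{ord}_FL$$
for the generic arc through $F$. For a generic arc with the orders $m_{li}$ it equals
$$\nu_l:=a(\beta_l)+\operatorname{ord}_{\beta_l}L .$$

Fix generators $y_1,y_2,\dots$ of the algebra $\mathcal O(X)$, finite in number. The point $\alpha_F$ is a specialization of $\beta_0$ and is different from it. Hence there is an $M$ such that some polynomial in the coefficients of the $y_i$ modulo $t^M$ vanishes at $\alpha_F$ but not at $\beta_0$. Choose $e$ so large that $ed\ge\nu_F$ and $ed_l\ge\nu_l+M$ for all $l$.

Let $\rho_i\in K[[s]][t]$ be the remainder of $\Gamma^*p_i$ under Weierstrass division by $q^e$. Let $R\subset K[[s]]$ be the $\mathbb C$-algebra generated by

- the coefficients of $q$,
- the coefficients of $\rho_1,\dots,\rho_n$, and
- the coefficients of the $\Gamma^*y_i$ modulo $t^M$.

This is a finitely generated domain. Let $\bar R\subset K$ be its image under $s\mapsto0$. By the choice of $M$, the surjection $R\to\bar R$ has a nonzero kernel, and so
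$$\dim R\ge\dim\bar R+1. \tag{1}$$

For $s=0$, the polynomial $\rho_i$ becomes the truncation of $p_i(\alpha_F)$ modulo $t^{ed}$. Lemma 1.6(i) therefore gives
$$\dim\bar R\ge ned-\nu_F. \tag{2}$$

To bound $\dim R$ from above, let $K^{(l)}\subset K'$ be the field generated over $\mathbb C$ by the coefficients of the $p_i(\beta_l)$ modulo $t^{ed_l}$. For $l=0$ we also adjoin the coefficients of the $y_i(\beta_0)$ modulo $t^M$. The lift of $\beta_l$ to $W$ is a specialization of a generic arc with the same orders $m_{li}$, and transcendence degrees do not increase under specialization. So by Lemma 1.6, using part (ii) when $l=0$,
$$\operatorname{trdeg}_{\mathbb C}K^{(l)}\le ned_l-\nu_l .$$

Now $\rho_i(c_l+t)\equiv p_i(\beta_l) \bmod t^{ed_l}$ for every $l$, and $\deg\rho_i<ed$. By the Chinese remainder theorem these congruences determine $\rho_i$. Hence $R$ lies in the field generated by $c_1,\dots,c_k$ and the $K^{(l)}$, and
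$$\dim R\le k+ned-\sum_{l=0}^k\nu_l. \tag{3}$$

From (1), (2) and (3) we get $\nu_F\ge1-k+\sum_l\nu_l$. This is the stated inequality. $\square$

**2.5.** *Proof of Theorem 0.4.* The origin of $\beta_0$ lies in $Z$, so $m_{0i}>0$ for some $D_i$ over $Z$. Hence $a(\beta_0)\ge a(D_i)\ge\mu$. Since all $a(\beta_l)\ge1$ and $\delta\ge0$, Proposition 2.4 gives $a(F)\ge\mu+1$.

If equality holds, then $a(D_i)=\mu$ and $\delta=0$. By Lemma 2.3 the wedge lifts to $Y$. So the origin of $\alpha_F$ on $Y$ is a specialization of the origin of $\beta_0$ on $Y$. The first is the generic point of the centre of $F$, and the second lies in the centre of $D_i$. $\square$

## 3. Upper bounds for log discrepancies

**3.1.** Let $G$ be a finite group of diagonal matrices acting on $\mathbb A^N$, of order $r$. Let $V\subset\mathbb A^N$ be a $G$-invariant, locally closed, normal affine subvariety of dimension $n$. We assume that $V$ is an open subscheme of
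$$\{\varphi_1=\dots=\varphi_c=0\},\qquad c=N-n,$$
and that $V\to U:=V/G$ is étale in codimension one. In this section log discrepancies are taken with respect to $U$.

Let $\lambda\in\mathbb Q_{\ge0}^N$ be such that the diagonal matrix $\exp(2\pi\sqrt{-1}\,\lambda)$ belongs to $G$. We write $t^\lambda u=(t^{\lambda_1}u_1,\dots,t^{\lambda_N}u_N)$, and we suppose that
$$\varphi_i(t^\lambda u)=t^{\kappa_i}\,\Phi_i(t,u),\qquad \kappa_i\in\mathbb Q,\quad \Phi_i\in\mathbb C[t,u].$$
Finally, let $T\subset U$ be a closed subset containing the image of
$$\{x\in V\mid x_i=0\text{ whenever }\lambda_i>0\}.$$

Arcs of the form $t^\lambda u(t)$ were used for quotient singularities by Denef and Loeser [DL2], and for quotients of complete intersections by Nakamura and Shibata [NS]. The count of equations below is close to the one by which Mourtada and Reguera [MR] bound the dimension of local rings of arc spaces.

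**3.2. Proposition.** *Let $F$ be a divisor over $U$ which is maximal for $T$. Suppose that $\alpha_F$ lifts to $V$ in the form $t^\lambda u(t)$ with $u\in K[[t]]^N$, where $K$ is an algebraic closure of the residue field of $\alpha_F$. Then*
$$a(F)\le\sum_{i=1}^N\lambda_i-\sum_{i=1}^c\kappa_i .$$

*Proof.* Let $\mathcal V_m$ be the scheme of solutions of $\Phi_1=\dots=\Phi_c=0$ modulo $t^m$. Let $\mathcal V_\infty$ be the inverse limit of the $\mathcal V_m$. The given $u$ defines a point $\xi\in\mathcal V_\infty$, with images $\xi_m\in\mathcal V_m$.

*First step: $\xi$ is the generic point of an irreducible component of $\mathcal V_\infty$.*

Consider the open subset of $\mathcal V_\infty$ consisting of the solutions $v$ for which $t^\lambda v$ has its origin in $V$. The Galois group of $t^{1/r}$ over $t$ acts on $t^\lambda v$ through $G$. So a $G$-invariant function evaluated at $t^\lambda v$ is a power series in $t$. This defines a morphism $\theta$ from that open subset to $U_\infty$. Its image lies in $U_\infty(T)$, and $\theta(\xi)=\alpha_F$.

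Suppose that $\xi'$ specializes to $\xi$. Then $\theta(\xi')=\alpha_F$, because $F$ is maximal. The functions $x_i^r$ are invariant, so for any point $v$ of the fibre $\theta^{-1}(\alpha_F)$ the series $v_i^r$ have their coefficients in the residue field of $\alpha_F$. The coefficients of $v$ are then algebraic over that field. Thus all points of this fibre are closed in it, and $\xi'=\xi$.

*Second step: a lower bound for the dimension of the closure of $\xi_m$.*

Let $e$ be the smallest order of a $c\times c$ minor of $\partial\Phi/\partial u$ along $u$, with $e=0$ if $c=0$. It is finite, because $t^\lambda u$ maps the generic point of the arc to the generic point of $V$. We claim that for $m>e$
$$\dim\overline{\{\xi_m\}}\ge nm-e. \tag{4}$$

By the first step, every element of the maximal ideal of $\mathcal O_{\mathcal V_\infty,\xi}$ is nilpotent. The prime ideal of $\xi_m$ is finitely generated, so it becomes nilpotent already in $\mathcal O_{\mathcal V_M,\xi_M}$ for some $M\ge m$. An irreducible component of $\mathcal V_M$ through $\xi_M$ therefore maps dominantly to $\overline{\{\xi_m\}}$. Its dimension is at least $nM$, since $\mathcal V_M$ is defined by $cM$ equations in $NM$ variables. It now suffices to show that the geometric fibre of $\mathcal V_M\to\mathcal V_m$ over $\xi_m$ has dimension at most $n(M-m)+e$.

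Choose $c$ coordinates giving a minor of order $e$. In the fibre, the other $n$ coordinates depend on $n(M-m)$ parameters. Let $v$ and $v+\epsilon$ be two points of the fibre for which these $n$ coordinates agree. We represent them by power series, and we let $J$ be the chosen $c\times c$ Jacobian matrix at $v$. As $\epsilon\equiv0 \bmod t^m$, Taylor's formula gives
$$(J+J')\,\epsilon\equiv0 \bmod t^M\qquad\text{with } J'\equiv0 \bmod t^m .$$
Since $\det J$ has order $e<m$, the matrix $1+J'J^{-1}$ is invertible over the power series ring. Hence $J\epsilon\equiv0 \bmod t^M$. The solutions of this linear system form a space of dimension $e$, which proves (4).

*Third step: the exact dimension.*

The residue $\omega$ of $dx_1\wedge\dots\wedge dx_N/(\varphi_1\cdots\varphi_c)$ generates the canonical sheaf of $V$. As $V\to U$ is étale in codimension one, $\nu(\omega)=a(F)$ in the notation of (1.5). For $|I|=n$, with complement $I'$, we have
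$$t^{-\lambda_I}dx_I=\pm\, t^{-\lambda_I}\det\Big(\frac{\partial\varphi}{\partial x_{I'}}\Big)\,\omega=\pm\, t^{\sum\kappa_i-\sum\lambda_i}\det\Big(\frac{\partial\Phi}{\partial u_{I'}}\Big)\,\omega .$$
So Lemma 1.6(i) gives, for large $m$,
$$\dim\overline{\{\xi_m\}}=nm-\Big(e+a(F)+\sum\kappa_i-\sum\lambda_i\Big).$$
Comparing with (4) finishes the proof. $\square$

We apply this twice to terminal threefolds, with different choices of $\lambda$.

**3.3. Corollary.** *Let $P$ be a singular point of a terminal threefold $U$, and let $F$ be a divisor which is maximal for $\{P\}$. Then $a(F)\le2$.*

*Proof.* Arcs with origin $P$ and log discrepancies of divisors over $P$ are unchanged by passing to an étale neighbourhood. By Artin approximation [A] we may thus assume that $U=V/\mu_r$ is one of the models of (1.4).

The arc $\alpha_F$ lifts to an arc $x(t^{1/r})$ on $V$ through the origin. The substitution $t^{1/r}\mapsto e^{2\pi\sqrt{-1}/r}t^{1/r}$ acts on this lift as some element $\sigma\in\mu_r$. Write $\sigma=\exp(2\pi\sqrt{-1}\,\lambda)$ with all $\lambda_i\in(0,1]$. Then the lift has the form $t^\lambda u(t)$.

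*First case: $\sigma\ne1$.* From the weights $(b,-b,1)$ we see that $\lambda_1+\lambda_2=1$ and $\lambda_3<1$. For a model of the second form, every monomial of $\varphi$ has positive $\lambda$-weight congruent to $\lambda_4$ modulo $\mathbb Z$, so we can take $\kappa_1=\lambda_4$. For both forms Proposition 3.2 gives $a(F)\le1+\lambda_3<2$.

*Second case: $\sigma=1$ and $V$ is a double point.* Now $\lambda=(1,1,1,1)$ and we can take $\kappa_1=2$. Hence $a(F)\le2$.

*Third case: $\sigma=1$ and $V=\mathbb A^3$.* We show that this does not occur. Here $x_i=t\,u_i(t)$ and $r>1$. Write a generator of $\mu_r$ as $\exp(2\pi\sqrt{-1}\,\lambda')$ with all $\lambda'_i\in(0,1)$, and put
$$x_i(s,t):=t^{\lambda'_i}(t-s)^{1-\lambda'_i}\,u_i(t).$$
Every invariant monomial in these expressions lies in $K[[s,t]]$, so they define a wedge on $U$. Its special arc is $\alpha_F$. Its generic arc has origin $P$, and $x_1^r$ has smaller order along it than along $\alpha_F$. This contradicts the maximality of $F$. $\square$

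**3.4. Corollary.** *Let $U$ be a terminal threefold and let $T$ be the support of an effective $\mathbb Q$-Cartier divisor on $U$. If $F$ is maximal for $T$ and $a(F)$ is an integer, then $a(F)=1$.*

*Proof.* We shrink $U$ around a closed point of the centre of $F$, and we let $V\to U$ be the index one cover at that point. By (1.4), $V$ is a local complete intersection. After shrinking further we can present it as in (3.1), and we can assume that $T$ is the zero set of a function $f\in\mathcal O(U)$.

We add one coordinate $x_0$, on which the group acts trivially, and one equation expressing $x_0=f$. We take $\lambda_0=1$, all other $\lambda_i=0$, and all $\kappa_i=0$.

The cover is obtained by extracting an $r$th root of a generator of $\mathcal O_U(rK_U)$. That generator has order $r(a(F)-1)$ along $F$, which is a multiple of $r$. So the cover is unramified over $F$, and $\alpha_F$ lifts to an arc on $V$ with integral powers of $t$. Along this arc $x_0$ vanishes at $t=0$, so the arc has the form $t^\lambda u(t)$. Proposition 3.2 gives $a(F)\le1$. $\square$

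## 4. The Nash valuations of a threefold

**4.1.** Let $X$ be a normal threefold. Theorem 0.3 is local on $X$, so we assume that $X$ is affine.

There is a crepant projective birational morphism $f:Y'\to Y$ with $Y'$ terminal and $\mathbb Q$-factorial [KM, 6.23 and 6.25]. Log discrepancies with respect to $Y'$ and $Y$ coincide. In particular $a(E)=1$ exactly when $E$ is a divisor on $Y'$.

Let $Z'\subset Y'$ be the inverse image of $Z$, and let $S'$ be the union of its two-dimensional components. Then $f(S')=S$. We need to choose $Y'$ with some care.

**4.2. Lemma.** *We can choose $Y'$ such that $f^{-1}(S)=S'$.*

*Proof.* We may assume that $S\neq\emptyset$. Take a linear system of Cartier divisors on $Y$ whose base locus is $S$, and let $H$ be a general member. Write $f^*H=B+S''$, where $S''$ is the fixed part of the pulled back system and $B$ is the moving part. The support of $S''$ is exactly $S'$.

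For small $\varepsilon>0$ we run the $(K_{Y'}+\varepsilon B)$-minimal model program over $Y$. Since $K_{Y'}$ is numerically trivial over $Y$, every contracted curve is $B$-negative. Such a curve lies in the base locus of the moving part, which has codimension at least 2. So every step is a flop, and the program ends with another crepant, terminal, $\mathbb Q$-factorial model.

On this model $B$ is nef over $Y$, and hence so is $-S''$. By the negativity lemma [KM, 3.39], a fibre of $f$ which meets the support of $S''$ is contained in it. $\square$

**4.3.** *Proof of Theorem 0.3.* Suppose first that $F$ is not a Nash valuation. By Theorem 0.4 we have $a(F)\ge\mu+1\ge2$, so (i) fails. If $a(F)=2$, then $\mu=1$ and equality holds in Theorem 0.4. The centre of $F$ on $Y$ then lies in $S$, so (ii) fails too.

Suppose now that $F$ is a Nash valuation, and take $Y'$ as in Lemma 4.2. The map $Y'_\infty\to X_\infty$ is injective on the arcs not contained in $Z'$. So $F$, considered over $Y'$, is maximal for $Z'$. It is then also maximal for every closed subset of $Z'$ containing its centre $C\subset Y'$.

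We first show that $a(F)\le2$. Recall that on a smooth variety the arcs with origin in an irreducible subset form an irreducible set. There are four possibilities for $C$.

- *$C$ is a surface.* Then $a(F)=1$.
- *$C$ is a curve.* Then $Y'$ is smooth at the generic point of $C$. Since $F$ is maximal for $C$, it is the divisor obtained by blowing up $C$, and $a(F)=2$.
- *$C$ is a singular point of $Y'$.* Then $a(F)\le2$ by Corollary 3.3.
- *$C$ is a smooth point of $Y'$.* Then maximality forces $C$ to be an isolated point of $Z'$. By Zariski's main theorem $Y'\to X$ is an isomorphism near $C$. This is impossible, because $C$ maps to a singular point of $X$.

It remains to exclude that $a(F)=2$ while the centre of $F$ on $Y$ lies in $S$. In that case $C\subset S'$ by Lemma 4.2, so $F$ is maximal for $S'$. As $Y'$ is $\mathbb Q$-factorial, Corollary 3.4 applies and gives $a(F)=1$, a contradiction. $\square$

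## 5. Special cases and examples

**5.1. Terminal singularities.** If $X$ is a terminal threefold, then $Y=X$ and $S=\emptyset$. So *the Nash valuations of $X$ are exactly the divisors over its singular points with discrepancy $a(F)-1\le1$*. This includes the types $cD$ and $cE$ and their quotients. For an isolated compound Du Val singularity, the Nash valuations are the divisors of discrepancy one over the singular point.

For the other isolated $\mathbb Q$-Gorenstein singularities, case (ii) of Theorem 0.3 disappears. Recall that Shokurov's *difficulty* of a terminal threefold is the number of exceptional divisors over it with discrepancy less than one.

**5.2. Proposition.** *Let $X$ be a normal $\mathbb Q$-Gorenstein threefold with a single singular point $P$, which is not terminal. Let $Y'\to X$ be a minimal model over $X$.*

(i) *The number of irreducible components of $X_\infty(P)$ is the number of exceptional divisors of $Y'\to X$ plus the difficulty of $Y'$.*

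(ii) *All Nash valuations are terminal valuations if and only if $Y'$ is Gorenstein.*

*Proof.* If $Y=X$, then $X$ is canonical and not terminal, so $S=\{P\}$. Otherwise $K_Y-g^*K_X$ is exceptional and $g$-ample, so its support is all of $g^{-1}(P)$ by [KM, 3.39]. In both cases $S=g^{-1}(P)$. By Theorem 0.3 the Nash valuations are the divisors over $P$ with $a(F)<2$.

Those with $a(F)=1$ are the exceptional divisors of $Y'\to X$. Every divisor with $1<a(F)<2$ is centred at a non-Gorenstein point of $Y'$, and so lies over $P$. This gives (i). Over a terminal point of index $r>1$ there is always a divisor of discrepancy $1/r$ [Ka], which gives (ii). $\square$

**5.3.** *Example.* Let $d=2k+1\ge5$, and let $X\subset\mathbb A^4$ be given by
$$x^d+y^d+z^d+xu^k=0 .$$
The blowing-up $g:Y\to X$ with weights $(1,1,1,2)$ has one exceptional divisor $E$, and $K_Y=g^*K_X+(4-d)E$ is $g$-ample. The only singular point of $Y$ has type $\frac12(1,1,1)$. So $Y$ is the canonical modification, and its difficulty is one.

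There are thus exactly two Nash valuations: $E$, and the plane obtained by blowing up the singular point of $Y$. The second one is uniruled and is not a terminal valuation.

**5.4.** *Example: two cones.* Let $X$ be the cone over a smooth cubic surface. Then $Y=X$ and $S$ is the vertex. The exceptional divisor $E$ of the blowing-up of the vertex has $a(E)=1$. Blowing up curves in $E$ gives infinitely many divisors with $a(F)=2$, and none of them is a Nash valuation.

Let $X$ instead be the cone over the smooth cubic scroll in $\mathbb P^4$. Now $Y$ is the small resolution given by the total space of $\mathcal O_{\mathbb P^1}(-1)\oplus\mathcal O_{\mathbb P^1}(-2)$, and $S$ is empty. No divisor over the vertex satisfies (i). The unique Nash valuation is obtained by blowing up the exceptional curve, and it satisfies (ii).
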